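\documentclass[a4paper]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}
\newtheorem*{theoC}{Theorem C}
\newtheorem*{theoD}{Theorem D}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\leng}{\operatorname{lg}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Str}{\mathcal{S}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\WW}{\mathbb{W}}

\begin{document}
\title{Moduli and cyclic liftings of local-local group schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}
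\begin{abstract}
We prove that the moduli space of commutative local-local group schemes of order $p^n$ is irreducible. Its general member is the kernel of the $n$-th power of Frobenius on a supersingular elliptic curve. This is the analogue for the Dieudonn\'e ring of Brian\c{c}on's theorem on the punctual Hilbert scheme. As an application we determine, for all $p$ and $n$, which group schemes are reductions of a cyclic group of order $p^n$ in characteristic zero. The same is done for abelian $p$-groups with two generators.
\end{abstract}
\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$ and put $W=W(k)$. All group schemes in this paper are commutative. A finite group scheme $G$ of $p$-power order over $k$ is a product
$$G=G_{\rm m}\times G_{\rm ll}\times G_{\rm et}$$
of a multiplicative, a local-local and an \'etale group scheme. Here \emph{local-local} means that the group scheme and its Cartier dual are both connected. The outer factors are determined by the finite groups $G^{\vee}(k)$ and $G(k)$. The middle factor has moduli.

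Let $A$ be a finite abelian group. We say that $G$ \emph{lifts to} $A$ if there are a finite extension $K$ of $W[1/p]$ and a finite flat group scheme $\G$ over $\mathcal{O}_K$ with $\G_k\cong G$ and $\G(\overline{K})\cong A$. By a theorem of Oort and Mumford \cite{OM}, every $G$ lifts to some $A$.

Much less is known when $A$ is prescribed, even if it is cyclic. The finite flat models of a cyclic group of order $p^n$ were classified by Tate and Oort \cite{TO} for $n=1$ and by Tossici \cite{To} for $n=2$. M\'ezard, Romagny and Tossici \cite{MRT} study general $n$ by means of Breuil--Kisin modules and of explicit equations of Kummer type. To our knowledge, the question of which group schemes occur as special fibres of such models has not been answered for general $n$. We answer it without classifying the models, by studying how local-local group schemes deform in characteristic $p$.

Let $W_n$ be the group of Witt vectors of length $n$ and let $\WW_n$ be the kernel of $F^n$ on it. For $n,r\geq 1$ let $\Q_n^r$ be the reduced projective scheme of subgroup schemes of order $p^n$ in $\WW_n^r$. Every local-local group scheme of order $p^n$ occurs in $\Q_n^n$. Let $E$ be a supersingular elliptic curve and let $E[F^n]$ be its unique subgroup scheme of order $p^n$. Our main result is the following.

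\begin{theoA}
The scheme $\Q_n^r\otimes k$ is irreducible of dimension $rn-1$. The subgroups which are isomorphic to $E[F^n]$ are dense in it.
\end{theoA}

Forgetting the embedding, we obtain

\begin{theoB}
Every local-local group scheme of order $p^n$ over $k$ is the special fibre of a finite flat group scheme over $k[[t]]$ whose geometric generic fibre is $E[F^n]$.
\end{theoB}

The $k$-valued points of $\Q_n^r$ are the submodules of colength $n$ of a free module of rank $r$ over the completed Dieudonn\'e ring $W[[F,V]]/(FV-p)$. For the commutative ring $\mathbb{C}[[x,y]]$ the corresponding irreducibility is due to Brian\c{c}on \cite{Br} if $r=1$, and to Ellingsrud and Lehn \cite{EL} in general. It is closely related to the irreducibility of the variety of pairs of commuting nilpotent matrices, see \cite{Ba}, \cite{Bas} and \cite{Pr}. Those proofs use linear changes of the coordinates $x,y$, or they move the support of a module inside a surface. We cannot do either. A sum of $F$ and $V$ is not semilinear, and $\alpha_p$ has no translates.

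Our proof has three steps. First we stratify $\Q_n^r$ by the Jordan type of $F$, in the same way as one stratifies the commuting variety in \cite{Ba}. We show that the general Dieudonn\'e module in each stratum is cyclic and has a simple socle. For commuting matrices compare Ko\v{s}ir and Oblak \cite{KO}. Secondly, we add one copy of $\alpha_p$ at a time, in the manner of \cite{EL}. This gives a lower bound for the dimension of an irreducible component which is too small by one. The components that it leaves possible consist generically of subgroups of supersingular $p$-divisible groups of height four. In the third step we arrange the subgroups of such a $p$-divisible group in a tree of projective lines, and we deform all of them at once by Zariski's connectedness theorem. The use of cyclic Dieudonn\'e modules as general points, and of the smallest minimal lattice containing a given one, is a technique from the moduli theory of $p$-divisible groups, see Li and Oort \cite{LO}, de Jong and Oort \cite{dJO}, and Viehmann \cite{Vi}.

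We return to the lifting problem.

\begin{theoC}
Let $G$ be a group scheme of order $p^n$ over $k$.
\begin{enumerate}
\item[(i)] $G$ lifts to $\Z/p^n\Z$ if and only if $G(k)$ and $G^{\vee}(k)$ are cyclic.
\item[(ii)] More generally, let $A$ be an abelian group of order $p^n$ which can be generated by two elements. Then $G$ lifts to $A$ if and only if there are subgroups $A_1\subseteq A_2\subseteq A$ with $A_1\cong G^{\vee}(k)$ and $A/A_2\cong G(k)$.
\end{enumerate}
\end{theoC}

In particular, every local-local group scheme is the reduction of a cyclic group, however large its Lie algebra is. The bound on the number of generators in (ii) is sharp. Indeed, if $G$ lifts to $A$, then $|A[p]|\leq |G[p]|$, and for $G=E[F^n]$ the right hand side is at most $p^2$.

In equal characteristic we have

\begin{theoD}
Let $G$ be local-local of order $p^n$ and let $n=a+b$ with $a,b\geq 0$. Then $G$ is the special fibre of a finite flat group scheme over $k[[t]]$ whose geometric generic fibre is $\Z/p^a\Z\times\mu_{p^b}$.
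\end{theoD}

The proof of Theorem C gives no bound on the ramification of $K$. We also leave open the case of groups $A$ with more than two generators. There the inequalities $|A[p^i]|\leq|G[p^i]|$ are necessary, and we do not know whether they are sufficient for local-local $G$ with $|G|=|A|$.

\section{Review of Dieudonn\'e theory}

\subsection{Dieudonn\'e modules}
Let $R$ be a perfect $\F_p$-algebra. We write $\sigma$ for the Frobenius of $W(R)$ and $[a]$ for the Teichm\"uller lift of $a\in R$. Let $\D(R)$ be the ring generated over $W(R)$ by $F$ and $V$, with the relations $FV=VF=p$, $Fa=\sigma(a)F$ and $Va=\sigma^{-1}(a)V$. The element $F$ is not a zero divisor, we have $F\D(R)=\D(R)F$, and $\D(R)/F\D(R)$ is a twisted polynomial ring in $V$ over $R$. The same holds with $F$ and $V$ interchanged. Let $\m$ be the ideal generated by $F$ and $V$.

We use the following theorem of Gabber, see \cite{La}, Section 6. We state it in its contravariant form.

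\begin{theorem}\label{thmgabber}
There is an anti-equivalence $G\mapsto M(G)$ between finite locally free group schemes of $p$-power order over $R$ and left $\D(R)$-modules which, as $W(R)$-modules, are finitely presented, killed by a power of $p$, and of projective dimension at most one. It commutes with base change between perfect rings. Over a perfect field it is the classical Dieudonn\'e functor.
\end{theorem}

The conditions on the module hold if it has a finite filtration whose graded pieces are finite free $R$-modules.

Let $K$ be a perfect field. Local-local group schemes of order $p^n$ over $K$ correspond to $\D(K)$-modules $M$ of length $\leng(M)=n$ over $W(K)$ on which $F$ and $V$ are nilpotent. Such a module is killed by $\m^n$. It is \emph{cyclic} if and only if $\leng(M/\m M)=1$. We call it \emph{cocyclic} if $\ker F\cap\ker V$ has length one. The latter means that the group scheme has exactly one subgroup of index $p$. We have
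$$M(\WW_n)=\D/(F^n,V^n),\qquad M(E[F^n])\cong \D/(\D(F-V)+\D F^n),$$
where the second isomorphism holds over $k$. For the classical theory see \cite{De}.

\subsection{The schemes $\Q_n^r$}
The closed subgroup schemes of a given order in a finite locally free group scheme are parametrised by a closed subscheme of a Grassmannian. In particular $\Q_n^r$ is projective over $\F_p$. From now on we fix $r$ and write $\Q_n=\Q_n^r$. A point of $\Q_n$ with values in a perfect field is an isomorphism class of tuples $(M,m_1,\dotsc,m_r)$, where $M$ is a module of length $n$ as above and the $m_i$ generate $M$.

The lengths of $M/F^iM$, $M/V^iM$, $M/\m M$ and $\ker F\cap\ker V$ are upper semicontinuous on $\Q_n$. Indeed, they measure the orders of kernels of homomorphisms built from Frobenius and Verschiebung on the universal subgroup or on its dual. Thus being cyclic and being cocyclic are open conditions.

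\section{The Jordan stratification}\label{secstrata}

\subsection{Statement of the Proposition}
The \emph{$F$-type} of a module $M$ as above is the partition $\lambda=(\lambda_1\geq\dotsb\geq\lambda_{\ell}>0)$ of $n$ with
$$\leng(F^lM/F^{l+1}M)=\#\{j\mid \lambda_j>l\}\qquad(l\geq 0).$$
Its number of parts is $\ell=\ell(\lambda)=\leng(M/FM)$. The $V$-type is defined in the same way. Let $\Str_{\lambda}$ and $\Str'_{\lambda}$ be the locally closed subschemes of $\Q_n$ on which the $F$-type, respectively the $V$-type, equals $\lambda$.

\begin{proposition}\label{propstrata}
Each nonempty $\Str_{\lambda}$ is geometrically irreducible of dimension at most $rn-\ell(\lambda)$. The module at its generic point is cyclic and cocyclic. The same holds for $\Str'_{\lambda}$.
\end{proposition}

We give the proof for $\Str_{\lambda}$. For $\Str'_{\lambda}$ one interchanges $F$ with $V$ and $\sigma$ with $\sigma^{-1}$ throughout.

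\subsection{Normal forms}
Let $M$ be a module of $F$-type $\lambda$ over a perfect field $K$.

\begin{definition}
A \emph{frame} of $M$ is a tuple $e_1,\dotsc,e_{\ell}$ which induces a basis of $M/FM$ and satisfies
$$F^{\lambda_i}e_i=0,\qquad Ve_i\in FM+\sum_{j>i}W(K)e_j .$$
\end{definition}

Frames exist. The kernel of $F^l:M/FM\to F^lM/F^{l+1}M$ is the image of $\ker F^l$. These kernels form a $V$-stable filtration of $M/FM$. As $V$ is nilpotent, it can be refined to a complete flag for which $V$ is strictly triangular. We choose a basis adapted to this flag and lift its $i$-th vector to $\ker F^{\lambda_i}$.

Given a frame, the $F^le_j$ with $\lambda_j>l$ form a basis of $F^lM/F^{l+1}M$. Hence every element of $M$ has a unique expansion
\begin{equation}\label{glexp}
\sum_{j=1}^{\ell}\ \sum_{0\leq l<\lambda_j}[a_{jl}]F^le_j,\qquad a_{jl}\in K .
\end{equation}
By uniqueness, it is killed by $F^s$ if and only if $a_{jl}=0$ for all $l<\lambda_j-s$. Let
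$$I=\{(i,j,l)\mid \max(\lambda_j-\lambda_i,0)\leq l<\lambda_j,\ \text{and } j>i \text{ if } l=0\}.$$
Since $Ve_i$ is killed by $F^{\lambda_i}$, there is a unique $c\in K^I$ with
\begin{equation}\label{glstr}
Ve_i=\sum_{(j,l):\,(i,j,l)\in I}[c_{ijl}]F^le_j\qquad (1\leq i\leq \ell).
\end{equation}
The next lemma shows that the constants $c$ satisfy no relations.

\begin{lemma}\label{lemfamily}
Let $R$ be a perfect ring and $c\in R^I$. Let $M(c)$ be the $\D(R)$-module with generators $e_1,\dotsc,e_{\ell}$ and relations (\ref{glstr}) and $F^{\lambda_i}e_i=0$. Then $F^lM(c)/F^{l+1}M(c)$ is a free $R$-module on the $F^le_j$ with $\lambda_j>l$. Moreover $\m^nM(c)=0$.
\end{lemma}

\begin{proof}
Let $\rho:\D(R)^{\ell}\to\D(R)^{\ell}$ be the linear map given by the relations (\ref{glstr}), and let $L$ be its cokernel. Modulo $F$, the $i$-th relation is $Ve_i$ minus an $R$-linear combination of the $e_j$. Considering degrees in $V$, we see that $\rho$ is injective modulo $F$ and that $L/FL$ is free on the $e_i$.

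The map $F$ is injective on $L$. Indeed, $Fx=\rho(y)$ implies $y=Fy'$ for some $y'$, and then $x=\rho(y')$. Thus $F^lL/F^{l+1}L$ is free on the $F^le_i$. Every element of $\overline{L}=L/F^{\lambda_1}L$ is therefore uniquely a sum $\sum_j\sum_{l<\lambda_1}[a_{jl}]F^le_j$.

Let $L'\subseteq\overline{L}$ be the submodule generated by the elements $f_i=F^{\lambda_i}e_i$, so that $M(c)=\overline{L}/L'$. We have
$$Vf_i=\sum_{j,l}[c_{ijl}^{p^{\lambda_i}}]F^{l+\lambda_i-\lambda_j}f_j,$$
and the exponents of $F$ are nonnegative by the definition of $I$. Hence the $f_i$ span $L'/FL'$ over $R$. By successive approximation, $L'$ consists exactly of the sums with $a_{jl}=0$ for $l<\lambda_j$. This gives the first assertion. On each graded piece of $M(c)$ the map $V$ is strictly triangular. So $M(c)$ has a filtration with $n$ steps which are killed by $\m$.
\end{proof}

\subsection{Proof of Proposition \ref{propstrata}}
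Let $R$ be the perfection of the polynomial ring over $k$ in variables $c_{ijl}$, $(i,j,l)\in I$, and in $rn$ further variables. We use the latter as the coefficients in (\ref{glexp}) of elements $m_1,\dotsc,m_r\in M(c)$. By Lemma \ref{lemfamily} and Theorem \ref{thmgabber}, the module $M(c)$ belongs to a group scheme $\G$ of order $p^n$ over $R$, and the $m_i$ define a homomorphism $\G\to\WW_{n,R}^r$. It is a closed immersion over an open subset $U\subseteq\Spec(R)$, namely where the $m_i$ generate. We obtain a morphism $U\to\Q_n\otimes k$.

If a module $M$ has a frame with constants $c$, then $M(c)\to M$ is a surjection between modules of the same length, and hence an isomorphism. So the image of $U$ is $\Str_{\lambda}\otimes k$, which is therefore irreducible.

Consider the generic point of $\Spec(R)$. On $M/FM$ the map $V$ is strictly triangular, and the entries $c_{i,i+1,0}$ next to the diagonal are nonzero. Thus its cokernel has dimension one and $M$ is cyclic. The space $\ker F$ has the basis $g_i=F^{\lambda_i-1}e_i$, and (\ref{glstr}) gives
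$$Vg_i=\sum_j\bigl[c_{i,j,\lambda_j-\lambda_i}^{p^{\lambda_i-1}}\bigr]g_j .$$
The sum runs over the $j$ with $\lambda_j>\lambda_i$, and the $j>i$ with $\lambda_j=\lambda_i$. Order the indices $j$ by the lexicographic order of the pairs $(\lambda_j,j)$. Then this is again a strictly triangular matrix with nonzero entries next to the diagonal. Its kernel has dimension one, so $M$ is cocyclic.

To bound the dimension we count points over $\F_q$. A point of $\Str_{\lambda}(\F_q)$ together with a frame is determined by $c$ and by the coefficients of the $m_i$. So there are at most $q^{|I|+rn}$ such pairs. On the other hand, if $(e_i)$ is a frame, then so is
$$e_i'=[u_i]e_i+\sum_{(j,l):\,(i,j,l)\in I}[a_{ijl}]F^le_j$$
for all $u\in(\F_q^{\times})^{\ell}$ and $a\in\F_q^I$, and these frames are distinct. Thus
$$|\Str_{\lambda}(\F_q)|\leq q^{rn}(q-1)^{-\ell}$$
for all powers $q$ of $p$. The Lang--Weil estimate gives $\dim\Str_{\lambda}\leq rn-\ell$.\qed

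\subsection{The main component}
From now on $\Q_n$ and its strata are considered over $k$. Let $\Q_n^E$ be the set of points at which the subgroup is geometrically isomorphic to $E[F^n]$. Let $\Q_n^0$ be its closure.

\begin{lemma}\label{lemmain}
The set $\Q_n^E$ is constructible, and $\Q_n^0$ is irreducible of dimension $rn-1$. It contains $\Str_{(n)}$ and $\Str'_{(n)}$.
\end{lemma}

\begin{proof}
Let $M_E$ be the module with one generator $e$ and relations $Ve=Fe$ and $F^ne=0$. It is defined over $\F_p$, and it is of the form $M(c)$ for $\lambda=(n)$. We keep this $c$ fixed and let only the $m_i$ vary. This exhibits $\Q_n^E$ as the image of an open subset of the perfection of $\mathbb{A}^{rn}$. Hence it is constructible and irreducible.

Over $\F_q$, the module $M_E$ has at least $(1-q^{-1})q^{rn}$ generating $r$-tuples. An endomorphism of $M_E$ is given by an element $m=\sum_{l<n}[a_l]F^le$ with $Fm=Vm$. This equation says that $a_l\in\F_{p^2}$ for $l<n-1$. So there are at most $p^{2n}q$ automorphisms, and $\Q_n^E$ has at least $(1-q^{-1})p^{-2n}q^{rn-1}$ points over $\F_q$. Thus $\dim\Q_n^0\geq rn-1$.

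Finally, $\Q_n^E$ is contained in both $\Str_{(n)}$ and $\Str'_{(n)}$. These are irreducible of dimension at most $rn-1$, so $\Q_n^E$ is dense in each of them.
\end{proof}

\begin{lemma}\label{lemlift}
Let $G\subseteq\WW_n^r$ be a $k$-valued point of $\Q_n$. Assume that $G$ is the special fibre of a finite flat group scheme $\G$ over $k[[t]]$ with geometric generic fibre $E[F^n]$. Then the point lies in $\Q_n^0$.
\end{lemma}

\begin{proof}
Let $R$ be the perfection of $k[[t]]$. By flatness, $F^n$ and $V^n$ vanish on $\G$, and hence on $M(\G_R)$. We lift the given generators of $M(G)$ to $M(\G_R)$. By Theorem \ref{thmgabber} this extends the embedding of $G$ to a homomorphism $\G_R\to\WW_{n,R}^r$. It is a closed immersion by Nakayama's lemma. The resulting $R$-valued point of $\Q_n$ has its generic point in $\Q_n^E$.
\end{proof}

\section{Subgroups in height four}\label{secfour}

\subsection{Statement of the Theorem}
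Let $X$ be a local-local $p$-divisible group of height $4$ and dimension $2$ over $k$. All its slopes equal $1/2$, since no other local-local isogeny class has this height and dimension. Let $L$ be its contravariant Dieudonn\'e module. In this section we assume that $L$ is cyclic, that is, that $X$ has $a$-number one.

\begin{theorem}\label{thmfour}
Every subgroup scheme of order $p^n$ of $X$ is the special fibre of a finite flat group scheme over $k[[t]]$ with geometric generic fibre $E[F^n]$.
\end{theorem}

The theorem will be applied through the following lemma. Let $\widehat{\D}$ be the $\m$-adic completion of $\D(k)$. It is noetherian, and its quotients by $F$ and by $V$ are twisted power series rings $k[[V]]$ and $k[[F]]$.

\begin{lemma}\label{lemembed}
Let $G$ be a finite local-local group scheme over $k$. Assume that $M=M(G)$ is cyclic and that $\leng(M/FM)=\leng(M/VM)=2$. Then $G$ is a subgroup of some $X$ as above.
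\end{lemma}

\begin{proof}
Write $M=\widehat{\D}/J$. The images of $J$ in $k[[V]]$ and in $k[[F]]$ are the ideals $(V^2)$ and $(F^2)$. Choose $P_1,P_2\in J$ which generate the first and the second image, respectively. One of $P_1$, $P_2$ and $P_1+P_2$ generates both. We call it $P$ and put $L=\widehat{\D}/\widehat{\D}P$.

Then $L/FL$ and $L/VL$ have length $2$. As $P$ is not a zero divisor modulo $F$ or modulo $V$, the maps $F$ and $V$ are injective on $L$, by the argument in Lemma \ref{lemfamily}. So $L$ has no $p$-torsion and $L/pL$ has length $4$. Being $p$-adically complete, $L$ is free of rank $4$ over $W$. The maps $F$ and $V$ are nilpotent on $L/pL$. Hence $L$ is the module of a group $X$ as required, and the surjection $L\to M$ embeds $G$ in $X$.
\end{proof}

In the proof of Theorem \ref{thmfour} we may assume $n\geq 2$.

\subsection{A tree of projective lines}
Let $T$ be the reduced projective scheme of subgroups of order $p^n$ of $X$. By a \emph{lattice} we mean a $W$-lattice in $L[1/p]$ which is stable under $F$ and $V$. Then $T(k)$ is the set of lattices of colength $n$ in $L$. For every lattice $N$, both $N/FN$ and $N/VN$ have length $2$. So either $N$ is cyclic, or $FN=VN=\m N$. In the second case $N$ is called \emph{superspecial}. The next lemma is well known. It is a special case of results in \cite{LO} and \cite{Vi}.

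\begin{lemma}\label{lemhull}
Let $N$ be a cyclic lattice. Then $\m N$ and $N^+=V^{-1}\m N$ are superspecial. The lattice $N^+$ contains $N$ with colength one, and it lies in every superspecial lattice which contains $N$.
\end{lemma}

\begin{proof}
Write $N=\widehat{\D}/J$. The images of $J$ in $k[[V]]$ and $k[[F]]$ are $(V^2)$ and $(F^2)$, so $J\subseteq\m^2$. Thus $\m N/\m^2N$ has length $2$, and $\m N$ is superspecial. So is $N^+$. We have $\m N\subseteq N\subseteq N^+$, where $\m N$ has colength one in $N$ and colength two in $N^+$. If $\Lambda\supseteq N$ is superspecial, then $\m N\subseteq\m\Lambda=V\Lambda$.
\end{proof}

The lattice $\Lambda_0=\m L$ is superspecial, and it contains every proper sublattice of $L$. We define a graph $\Gamma$. Its vertices are the superspecial sublattices of $\Lambda_0$ of colength $n-2$, called \emph{line vertices}, and those of colength $n-1$, called \emph{point vertices}. Its edges are the inclusions. The point vertices are elements of $T(k)$.

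Taking invariants under $V^{-1}F$ identifies superspecial lattices with lattices in a two-dimensional vector space over the quaternion division algebra over $\mathbb{Q}_p$. The map $F$ acts as a uniformiser, and colengths are preserved. The homothety classes of these lattices form a tree in which each vertex has $p^2+1$ neighbours (\cite{Se}, II.1). Each class has a unique representative whose elementary divisors $(i,j)$ with respect to $\Lambda_0$ satisfy $i+j\in\{n-2,n-1\}$. This representative lies in $\Lambda_0$ if and only if $|i-j|\leq n-1$. Hence $\Gamma$ is the ball of radius $n-1$ around the class of $\Lambda_0$. Its \emph{leaves} are the point vertices with elementary divisors $(0,n-1)$.

\begin{lemma}\label{lemtree}
A connected closed subset $\Sigma\subseteq T$ which contains all leaves of $\Gamma$ is equal to $T$.
\end{lemma}

\begin{proof}
For a line vertex $\Lambda$, let $T_{\Lambda}\subseteq T$ be the closed subset of lattices contained in $\Lambda$. It parametrises the subgroups of order $p$ of a superspecial quotient of $X$, that is, of $\alpha_p^2$. So it is an irreducible curve, homeomorphic to $\mathbb{P}^1$. By Lemma \ref{lemhull}, a cyclic lattice $N\in T(k)$ lies on exactly one of these curves, namely on $T_{N^+}$. A point vertex lies on the curves of its neighbours in $\Gamma$. Thus the $T_{\Lambda}$ cover $T$, and two of them can only meet in a common neighbour.

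Suppose that some $T_{\Lambda}$ is not contained in $\Sigma$. Then $\Sigma\cap T_{\Lambda}$ is finite. For each of the $p^2+1$ neighbours $y$ of $\Lambda$, let $\Gamma_y$ be the connected component of $\Gamma\setminus\{\Lambda\}$ containing $y$. Let $T_y$ be the union of $\{y\}$ and of the curves of the line vertices in $\Gamma_y$. As $\Gamma$ is a tree, the closed sets $T_y$ are pairwise disjoint. Each $\Gamma_y$ contains a leaf, so each $T_y$ meets $\Sigma$. The complement of the union of the $T_y$ in $\Sigma$ is a finite set of closed points of $T_{\Lambda}$. This contradicts the connectedness of $\Sigma$.
\end{proof}

\begin{lemma}\label{lemleaf}
The subgroup of $X$ given by a leaf of $\Gamma$ is of the form $Y[F^n]$, for a $p$-divisible subgroup $Y\subset X$ of height $2$.
\end{lemma}

\begin{proof}
Let $N$ be the leaf. There is a decomposition $\Lambda_0=\Lambda'\oplus\Lambda''$ into Dieudonn\'e modules of rank $2$ with $N=\Lambda'\oplus F^{n-1}\Lambda''$. Let $\varphi$ be the projection to $\Lambda''[1/p]$. The Dieudonn\'e lattices in this space are the $F^i\Lambda''$. From $\m\varphi(L)=\varphi(\Lambda_0)=\Lambda''$ we get $\varphi(L)=F^{-1}\Lambda''$. The kernel of $L\to\varphi(L)/F^n\varphi(L)$ contains $N$ and has colength $n$, so it equals $N$. We take for $Y$ the subgroup given by the surjection $L\to\varphi(L)$.
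\end{proof}

\subsection{Proof of Theorem \ref{thmfour}}
Let $\mathcal{X}$ be the universal deformation of $X$ in characteristic $p$. Its base is the spectrum of a power series ring over $k$ in the entries of a $2\times 2$ matrix $\Theta$. Let $H$ be the locus where $\mathcal{X}$ is not ordinary.

We recall why $H$ is regular. Let $\binom{A}{C}$ be the reduction modulo $p$ of the first block column of a display matrix of $X$. It has rank $2$. The Hasse--Witt matrix of $\mathcal{X}$ is $A+\Theta C$ (\cite{Zi}, 2.2), and $H$ is defined by its determinant. As $X$ has $a$-number one, $A$ has rank one. Its adjugate is $vw^t$, with nonzero vectors $v,w$ and $Av=0$. The linear term of the determinant is $w^t\Theta Cv$. It is nonzero because $Cv\neq 0$. So $H$ is regular, and in particular integral and normal.

Let $H^{\circ}\subseteq H$ be the open subset where the \'etale and the multiplicative part of $\mathcal{X}$ are both nonzero. At a geometric point of $H^{\circ}$ the local-local part has height $2$. So there is exactly one local-local subgroup of order $p^n$ at such a point, and it is isomorphic to $E[F^n]$.

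Let $Y\subset X$ be as in Lemma \ref{lemleaf}. Choose a deformation $\mathcal{Y}'$ of $X/Y$ over $k[[t]]$ with ordinary generic fibre. Then $X$ deforms to an extension
\begin{equation}\label{glext}
0\to Y_{k[[t]]}\to\mathcal{X}_Y\to\mathcal{Y}'\to 0 .
\end{equation}
This follows from Grothendieck--Messing theory \cite{Me}, applied successively to the rings $k[t]/(t^i)$. At each step, given liftings of the Hodge filtrations of the two outer terms are induced by some lifting of the Hodge filtration of the middle term. The deformation $\mathcal{X}_Y$ defines a morphism $\Spec k[[t]]\to H$ which maps the generic point to $H^{\circ}$. In particular $H^{\circ}$ is nonempty.

Let $\mathcal{T}\to H$ be the projective scheme of subgroups of order $p^n$ of $\mathcal{X}$ which are killed by $F^n$ and $V^n$. Its reduced closed fibre is $T$. Its geometric fibres over $H^{\circ}$ consist of one point. Hence $\mathcal{T}|_{H^{\circ}}$ is homeomorphic to $H^{\circ}$. Let $\mathcal{T}^0$ be its closure, with the reduced structure. It is integral, and its function field is purely inseparable over that of $H$. Let $\mathcal{T}^0\to H'\to H$ be the Stein factorisation. As $H$ is normal, $H'\to H$ is radicial. By Zariski's connectedness theorem, the closed fibre $\Sigma\subseteq T$ of $\mathcal{T}^0$ is connected.

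The subgroup $Y[F^n]_{k[[t]]}$ of (\ref{glext}) defines a $k[[t]]$-valued point of $\mathcal{T}^0$. By Lemma \ref{lemleaf}, all leaves of $\Gamma$ therefore lie in $\Sigma$. Lemma \ref{lemtree} gives $\Sigma=T$.

Thus every point $x\in T(k)$ lies in $\mathcal{T}^0$. In the completed local ring of $\mathcal{T}^0$ at $x$ we choose an integral curve whose generic point lies over $H^{\circ}$. Its normalisation is $\Spec k[[t]]$. The pullback of the universal subgroup is the required deformation.\qed

\section{Irreducibility}

\subsection{Adding one copy of $\alpha_p$}

\begin{proposition}\label{proplower}
Let $n\geq 2$, and assume that $\Q_{n-1}$ is irreducible of dimension $r(n-1)-1$. Then every irreducible component of $\Q_n$ has dimension at least $rn-2$.
\end{proposition}

\begin{proof}
Let $B=W_n^r$, and let $B'\cong W_{n-1}^r$ be the kernel of the projection $B\to\mathbb{G}_a^r$. We regard the universal subgroup $\G$ over $\Q_{n-1}$ as a subgroup of $B'$. There is an exact sequence of smooth group schemes over $\Q_{n-1}$,
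$$0\to B'/\G\to B/\G\to\mathbb{G}_a^r\to 0 .$$
So $\mathcal{E}'=\Lie(B'/\G)$ is a subbundle of rank $(n-1)r$ of the bundle $\mathcal{E}=\Lie(B/\G)$ of rank $nr$. The $p$-operation on $\mathcal{E}$ is $p$-linear. It takes values in $\mathcal{E}'$, because it vanishes on $\Lie(\mathbb{G}_a^r)$.

In the bundle of lines in $\mathcal{E}$, let $Z$ be the locus of lines which are killed by the $p$-operation. It is the zero locus of a section of $\mathcal{O}(p)\otimes\mathcal{E}'$. By Krull's theorem, each irreducible component of $Z$ has dimension at least
$$\bigl(r(n-1)-1\bigr)+(nr-1)-(n-1)r=rn-2 .$$

By the correspondence between group schemes of height one and restricted Lie algebras (\cite{SGA3}, VII$_{\rm A}$.7), the universal line on $Z$ defines a subgroup of $B/\G$ which is locally isomorphic to $\alpha_p$. Its inverse image in $B$ defines a morphism $f:Z\to\Q_n$.

Let $G'\in\Q_n(k)$. A subgroup of index $p$ in $G'$ is killed by $F^{n-1}$ and $V^{n-1}$, so it is a point of $\Q_{n-1}$. The quotient is $\alpha_p$. Hence the $k$-valued points of $f^{-1}(G')$ are the subgroups of index $p$ in $G'$. If $M(G')$ is cocyclic, the fibre consists of exactly one point.

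Let $C$ be an irreducible component of $\Q_n$. The strata $\Str_{\lambda}$ are irreducible, so $C$ is the closure of one of them. By Proposition \ref{propstrata} we can choose a cocyclic point $x\in C(k)$ which lies on no other component. Let $Z'$ be an irreducible component of $Z$ through $f^{-1}(x)$. Then $f(Z')\subseteq C$, and $f|_{Z'}$ has a nonempty finite fibre. Thus $\dim C\geq\dim Z'\geq rn-2$.
\end{proof}

\subsection{Proof of Theorems A and B}
By Lemma \ref{lemmain}, Theorem A says that $\Q_n=\Q_n^0$. We prove this by induction on $n$. For $n=1$ it holds because $E[F]=\alpha_p$ is the only local-local group scheme of order $p$.

Let $n\geq 2$ and let $C$ be an irreducible component of $\Q_n$. It is the closure of some $\Str_{\lambda}$, and also the closure of some $\Str'_{\mu}$. Propositions \ref{propstrata} and \ref{proplower} give $\ell(\lambda)\leq 2$ and $\ell(\mu)\leq 2$.

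If $\lambda$ or $\mu$ has only one part, then $C\subseteq\Q_n^0$ by Lemma \ref{lemmain}. Otherwise, the module $M$ at a general closed point of $C$ is cyclic and satisfies $\leng(M/FM)=\leng(M/VM)=2$. By Lemma \ref{lemembed} and Theorem \ref{thmfour}, its group scheme deforms to $E[F^n]$. By Lemma \ref{lemlift} the point lies in $\Q_n^0$. So $C\subseteq\Q_n^0$ in this case as well. This proves Theorem A.

Now let $G$ be local-local of order $p^n$. Its Dieudonn\'e module is generated by $n$ elements, so $G$ defines a point $x$ of $\Q_n^n$. The dense constructible set $\Q_n^E$ contains a dense open subset. We choose an irreducible curve through $x$ which meets this open subset, normalise it, and complete at a point over $x$. (If $n=1$ we take the constant family instead.) The pullback of the universal subgroup proves Theorem B.\qed

\section{Application to liftings}

\subsection{The local-local case}
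Let $\mathcal{B}$ be the affine $W$-scheme of finite type which parametrises the structures of a commutative and cocommutative Hopf algebra on the free module of rank $p^n$. The group $GL_{p^n}$ acts on it. Over an algebraically closed field, its orbits are the isomorphism classes of group schemes of order $p^n$. Theorem B shows that the orbit of every local-local group scheme lies in the closure of the orbit of $E[F^n]$.

\begin{proof}[Proof of Theorem D]
Let $\mathcal{E}$ be a deformation of $E$ over $k[[t]]$ with ordinary generic fibre. After a finite base change, its generic fibre contains a subgroup $\Z/p^a\Z\times\mu_{p^b}$. The special fibre of the flat closure of this subgroup has order $p^n$, so it is $E[F^n]$. Thus the closure of the orbit of $\Z/p^a\Z\times\mu_{p^b}$ in $\mathcal{B}_k$ contains the orbit of $E[F^n]$, and hence that of $G$. A curve in this closure which passes through a point representing $G$ and meets the open orbit gives the required family.
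\end{proof}

\begin{proposition}\label{propll}
A local-local group scheme $G$ of order $p^n$ lifts to every abelian group $A$ of order $p^n$ with at most two generators.
\end{proposition}

\begin{proof}
Over $W[1/p]$ the universal group scheme is \'etale. So the locus where its geometric fibres are isomorphic to $A$ is open and closed in $\mathcal{B}_{W[1/p]}$. Let $\mathcal{B}_A$ be its scheme-theoretic closure in $\mathcal{B}$. It is stable under $GL_{p^n}$, and it is flat and of finite type over $W$. Hence each of its $k$-valued points lifts to an $\mathcal{O}_K$-valued point, for some finite extension $K$ of $W[1/p]$. It follows that a group scheme lifts to $A$ if and only if its orbit lies in $\mathcal{B}_A$.

By Theorem B it remains to treat $G=E[F^n]$. We lift $E$ to an elliptic curve over $W$. Over a finite extension $K$, its generic fibre contains a subgroup isomorphic to $A$. The flat closure of this subgroup has special fibre $E[F^n]$.
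\end{proof}

\subsection{The general case}

\begin{lemma}\label{lempush}
Let $A'\subseteq A$ be finite abelian $p$-groups, and let $G'$ be a connected group scheme which lifts to $A'$. Then $G'\times A/A'$ lifts to $A$.
\end{lemma}

\begin{proof}
Let $\G'$ be a lifting over $\mathcal{O}_K$. After enlarging $K$ we may assume $\G'(\mathcal{O}_K)=A'$. Embed the constant group scheme $A'$ in $\G'\times A$ by $a\mapsto(-a,a)$, and let $\G$ be the quotient. It is finite and flat, and its generic fibre is $A$. As $G'(k)=0$, its special fibre is $G'\times A/A'$.
\end{proof}

\begin{proof}[Proof of Theorem C]
We prove (ii). Let $\G$ be a lifting of $G$ to $A$. Let $\G^0$ be its identity component, and let $\G_{\rm m}\subseteq\G^0$ be the dual of the maximal \'etale quotient of $\G^{\vee}$. Then $A_1=\G_{\rm m}(\overline{K})$ and $A_2=\G^0(\overline{K})$ have the stated properties.

Conversely, let $A_1\subseteq A_2$ be given. We write $A^*$ for the character group of a finite abelian group $A$. The subgroup $(A_2/A_1)^*$ of $A_2^*$ has at most two generators, and it has the same order as $G_{\rm ll}$. By Proposition \ref{propll}, $G_{\rm ll}^{\vee}$ lifts to it. By Lemma \ref{lempush}, $G_{\rm ll}^{\vee}\times A_1^*$ lifts to $A_2^*$. The constant group scheme $A_1^*$ is isomorphic to $G_{\rm m}^{\vee}$. Taking Cartier duals, we see that $G_{\rm ll}\times G_{\rm m}$ lifts to $A_2$. This group scheme is connected, and a second application of Lemma \ref{lempush} shows that $G$ lifts to $A$.

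For (i) let $A$ be cyclic. As $|G(k)|\cdot|G^{\vee}(k)|$ divides $p^n$, subgroups $A_1\subseteq A_2$ as in (ii) exist if and only if $G(k)$ and $G^{\vee}(k)$ are cyclic.
\end{proof}

\end{document}
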